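\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\slk{\operatorname{sl}}
\def\tb{\operatorname{tb}}

\begin{document}

\title{Almost every prime knot is transversely nonsimple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an alternating tangle such that every prime knot containing it is transversely nonsimple. We deduce that, when knots are ordered by crossing number, almost all prime knots and almost all prime alternating knots are transversely nonsimple.
\end{abstract}

\maketitle

\section{Introduction}

A knot type in the standard contact $3$-sphere is \textit{transversely simple} if any two of its transverse representatives with equal self-linking number are transversely isotopic. The unknot, torus knots and the figure eight knot have this property; see \cite{Et}. The first knots shown to lack it were closed $3$-braids \cite{BM} and a cable of the trefoil \cite{EH3}. Further examples came from the invariant $\widehat\theta$ in knot Floer homology, among them the two-parameter family of prime knots of Khandhawit and Ng \cite{KN} and the two-bridge knots of Ozsv\'ath and Stipsicz \cite{OS}. Transverse representatives have since been classified for twist knots \cite{ENV} and for cables of positive torus knots \cite{ELT}, and there is now an algorithm that compares two given transverse knots \cite{DP}.

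Each of these nonsimplicity proofs uses knowledge of the entire knot, such as a grid diagram or a decomposition of the complement. They leave open whether nonsimplicity is the exception or the rule. In this paper we show that it is the rule, and that it can be forced locally. Say that a knot \textit{contains} a two-string tangle $\tau$ if some ball meets the knot in a copy of $\tau$.

\begin{theorem}\label{thm:local}
For every $N$ there is a prime alternating tangle $\tau_N$ such that each prime knot containing $\tau_N$, with either orientation, has at least $N$ distinct transverse representatives of maximal self-linking number.
\end{theorem}

Nothing is assumed about the rest of the knot. In particular, we do not need to know its maximal self-linking number, and its Floer invariants may vanish.

\begin{theorem}\label{thm:generic}
Let $\K$ be the class of prime knots or the class of prime alternating knots, and fix $N$. Among the knots in $\K$ with at most $n$ crossings, the proportion having fewer than $N$ transverse representatives of maximal self-linking number is at most $\exp(-c(\log n)^{3/2})$ for all large $n$, where $c=c(N)>0$. In particular, almost every knot in $\K$ is transversely nonsimple.
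\end{theorem}

A Legendrian simple knot is transversely simple \cite{Et}, so almost every knot in $\K$ is also Legendrian nonsimple. Prime alternating knots other than the $(2,k)$ torus knots are hyperbolic \cite{Me}, so the phenomenon is not confined to satellites. We do not prove Theorem~\ref{thm:generic} for the class of all hyperbolic knots, and we do not expect the rate to be optimal.

The closest precedent for Theorem~\ref{thm:local} is the connected sum theorem of Etnyre and Honda \cite{EH2}, which treats spheres meeting the knot twice. We borrow its method of following a surface through an isotopy. A sphere meeting the knot four times has infinitely many possible dividing sets, and the unknown part of the knot could favor any of them. Our main tool is a tangle that forces one particular dividing set to be available whenever the self-linking number is maximal (Proposition~\ref{prop:anchor}). It plays the part of uniform thickness in \cite{EH3}, and the first step of its proof is modeled on the imbalance arguments used there. Convex four-punctured spheres were used for particular knots in \cite{ENV,FV}.

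Theorem~\ref{thm:generic} also needs a pattern theorem, saying that most knots contain a given tangle. Such theorems, with exponential rates, are due to Thistlethwaite \cite{Th} for alternating links and to Chapman \cite{Ch} for alternating knots. For prime knots, Belousov and Malyutin \cite{BeM} showed that the satellites of a given knot have positive upper density, and our disposable discs generalize their soluble crossings. We include a proof of the version we need, covering both classes at once.

Section~\ref{sec:tangles} sets up transverse tangles. Theorems~\ref{thm:local} and~\ref{thm:generic} are proved in Sections~\ref{sec:local} and~\ref{sec:generic}.

\section{Tangles, Convex Spheres, and Transverse Knots}\label{sec:tangles}

\subsection{Tangles and slopes}\label{ssec:top}

A \textit{tangle} is a ball containing two properly embedded arcs, up to orientation-preserving homeomorphism. It is \textit{prime} if it has no local knot and no disc separates its strands. Two nested balls are \textit{parallel} if they meet the knot in tangles and the region between them is a product.

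Essential curves on a four-punctured sphere are indexed by \textit{slopes}, that is, primitive vectors $\pm v\in\Z^2$. The curves $v,w$ meet in $2|\det(v,w)|$ points, and they partition the punctures in the same way exactly when $\det(v,w)$ is even. A half twist about $v$ acts by $w\mapsto w\pm\det(v,w)v$, with the sign determined by its handedness.

We usually equip a tangle with an \textit{equator}, of slope $(1,0)$, separating its left ends from its right ends. The \textit{denominator} of $(u,d)$ is then $|d|$. The rational tangle $u/d$ is the trivial tangle whose strands are separated by a disc with boundary $(u,d)$. The integer tangles are the $2$-braids $\sigma^j$. Horizontal juxtaposition is written $+$. An oriented tangle is \textit{coherent} if both strands enter on one side of the equator and leave on the other.

We use three topological results.
\begin{itemize}
\item (Lickorish \cite{Li}.) Consider sums with no closed component. A sum of two or more rational tangles of denominator at least $2$ is prime. A sum of a prime tangle and a locally unknotted tangle is prime, unless a disc in the latter separates its left ends from its right ends.
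\item (Krebes \cite{Kr}.) If both closures of a tangle have determinant divisible by $3$, then so does every knot containing it. In particular the unknot contains neither $\frac13+\frac23$ nor $\frac13+\frac12+\frac13$.
\item (Bonahon--Siebenmann \cite{BS}; see also \cite{BMP}.) The orbifold with cone angle $\pi$ along a prime knot has a characteristic splitting, along tori and four-punctured spheres, that is unique up to isotopy. A finite-volume hyperbolic suborbifold with incompressible boundary is isotopic to one of its pieces. A Seifert fibered suborbifold with incompressible boundary, whose base has negative Euler characteristic, is isotopic to a fibered suborbifold of a Seifert piece.
\end{itemize}

\subsection{Convex spheres}

We assume familiarity with convex surfaces \cite{Gi,Ho}. Let $T$ be a transverse link and let $B$ be a ball whose boundary meets $T$ in four points. Call $B$ \textit{normal} if $\partial B$ is convex and has elliptic tangencies with the contact planes at these points. Flexibility, Legendrian realization and bypass attachment are always applied away from small discs around the four points.

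By Giroux's criterion the dividing set of a normal ball is one circle. The points where $T$ leaves $B$ lie in the positive region and those where it enters lie in the negative region. The circle thus has a slope, which we call the \textit{state} of $B$. If the tangle in $B$ is coherent, the state has even denominator. We call $B$ \textit{standard} if its state is the equator. Any normal ball, and also its complement, is standard if we declare the state to be the equator.

The following three observations are used throughout.

\smallskip
(a) Suppose a Legendrian curve with $\tb=-m$ is joined to the equator by an annulus that misses $T$ and is otherwise disjoint from $\partial B$. Push $\partial B$ along the annulus until it contains the curve, and make it normal relative to the curve. The dividing set meets the curve $2m$ times, so the new state has denominator at most $m$. If $m=1$ and the tangle is coherent, the new ball is standard. Conversely, if the state has denominator $d$, then the equator has a Legendrian realization with $\tb=-\max(d,1)$.

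\smallskip
(b) Suppose the boundaries of two normal balls are identified, preserving orientations, states, and entering and leaving points. By flexibility and the uniqueness of tight balls \cite{El}, we can \textit{transplant} the transverse tangle in one ball into the other.

\smallskip
(c) If $X,X'$ are transverse tangles in the same ball with the same ends, then $\slk(X\cup Y)-\slk(X'\cup Y)$ does not depend on the outside tangle $Y$. Indeed, $\slk$ is the linking number with a pushoff along a global trivialization of the contact structure, and the cycle $X-X'$ bounds inside the ball. We may therefore compare the self-linking numbers of $X$ and $X'$.

\smallskip
A box around $\sigma^j$ in a closed braid is a standard ball. By transplanting, every standard ball contains a \textit{standard braid} of each integer slope.

\begin{proposition}\label{prop:braid}
Let $X$ be a transverse tangle in a standard ball that is smoothly a $2$-braid. Then the self-linking number of $X$ is at most that of the standard braid with the same slope. If equality holds, the two are transversely isotopic relative to their ends.
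\end{proposition}

\begin{proof}
Identify the ball with a box in the front projection, and $X$ with the positive pushoff of a Legendrian $2$-braid $\sigma^j$. By Etnyre and V\'ertesi \cite{EV}, such a braid is a stabilization of $j$ positive crossings if $j\geq0$. If $j<0$, it is a stabilization of a word of length $|j|$ in two blocks $S$ and $Z$, each consisting of a negative crossing and a zigzag. One of these blocks contributes $-1$ to $\slk$ and the other contributes $-3$. Thus $\slk$ is greatest exactly when the second block and positive stabilizations are absent. In that case the pushoff is the standard braid; compare \cite[Section 2]{KN}.
\end{proof}

Given a standard ball and an integer slope, the \textit{closure} of the tangle in the ball is the link obtained by putting the standard braid of that slope outside. It is well defined up to transverse isotopy by Proposition~\ref{prop:braid}. Call a transverse knot \textit{maximal} if it has the greatest self-linking number in its knot type.

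\begin{proposition}\label{prop:nested}
Let $T$ be maximal, and let $P\subset P'$ be parallel standard balls with parallel equators. Then the closures of $T\cap P$ and $T\cap P'$, for corresponding slopes, are transversely isotopic.
\end{proposition}

\begin{proof}
The part of the second closure outside $P$ is smoothly a $2$-braid in a standard ball. By Proposition~\ref{prop:braid}, either the two closures are isotopic or the second has smaller self-linking number. In the latter case, transplanting $T\cap P$ into $P'$ would increase $\slk(T)$ without changing its knot type.
\end{proof}

A trivial tangle is parallel to a neighborhood of a \textit{core arc} joining its two strands.

\begin{proposition}\label{prop:thin}
Let $\gamma$ be a Legendrian core arc of a transverse trivial tangle of slope $v$. A thin neighborhood of $\gamma$ can be made normal, with state $\Gamma$ satisfying $|\det(v,\Gamma)|=1$. Stabilizing $\gamma$ changes $\Gamma$ by a full twist about $v$, always of the same handedness. For a standard braid, $\gamma$ can be chosen so that $\Gamma$ is the equator.
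\end{proposition}

\begin{proof}
On the tube around $\gamma$ the dividing set consists of two arcs following the contact framing, and the meridian of the tube is $v$. Stabilization lowers the framing by one and changes nothing near the ends. For the last statement, take two vertical lines in $(\mathbb{R}^3,\ker(dz-y\,dx))$ joined by a short segment of the $y$-axis.
\end{proof}

\subsection{A tangle with sharp closures}

Let $\alpha$ be the tangle obtained from the $3$-braid $\sigma_2^2\sigma_1^{-2}\sigma_2$ by closing the third strand. It is alternating and its strands run from left to right. It is a vertical sum of two rational tangles with denominators $2$ and $3$, so it is prime.

\begin{proposition}\label{prop:sharp}
For every $j\in\Z$, transverse representatives of the closure of $\alpha+\sigma^j$ have $\slk\leq j-2$, and those of the closure of $\sigma^j$ have $\slk\leq j$.
\end{proposition}

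\begin{proof}
Normalize the HOMFLY-PT polynomial by $a^{-1}P_+-aP_-=zP_0$ and set $z=1$. For a $k$-braid $\beta$ with exponent sum $w$, let $t(\beta)$ be the coefficient of $a^{w-k+1}$. If $t(\beta)\neq0$, the closed braid has maximal self-linking number by the Morton--Franks--Williams inequality \cite{FW,Mo}.

The function $t$ is a trace on the Hecke algebra with $\sigma_i-\sigma_i^{-1}=1$. It is unchanged by positive stabilization and by adding a trivial strand, and it vanishes on negative stabilizations. Hence $t(\sigma_1^j)$ is the Fibonacci number $F_{j+1}$. This is nonzero unless $j=-1$, when the closure is an unknot, and the second bound follows.

Next, $\sigma_2^2=\sigma_2^{-1}+2$ and $\sigma_2^{-1}\sigma_1^{-2}\sigma_2=\sigma_1\sigma_2^{-2}\sigma_1^{-1}$, while $\sigma_2^{-2}=1-\sigma_2^{-1}$. Therefore
\[
t(\sigma_2^2\sigma_1^{-2}\sigma_2\sigma_1^j)=t(\sigma_2^{-2}\sigma_1^j)+2t(\sigma_1^{j-2})=F_{j+1}+2F_{j-1}.
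\]
The numbers $F_{j+1}$ and $F_{j-1}$ never have opposite signs and are never both zero. So this closed $3$-braid, which has $\slk=j-2$, is maximal.
\end{proof}

Reversing both strands affects neither bound. Removing a box from the closed $3$-braid gives a transverse copy of $\alpha$ in a standard ball. By inserting such copies into a standard braid, we obtain a \textit{standard realization} of any sum of braids and copies of $\alpha$. Its closure has $\slk=j-2$, where $j$ is the total exponent of the braids in the closure.

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

Let $A=\rho_1+\rho_2+\alpha+\alpha$, where $\rho_1\equiv\frac13$ and $\rho_2\equiv\frac23$ modulo $\Z$ are rational tangles chosen so that $A$ is alternating. The point of the next result is that it applies to every ball meeting $T$ in $A$, however that ball is positioned.

\begin{proposition}\label{prop:anchor}
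Let $T$ be maximal, and let $B$ be a ball meeting $T$ in a coherent copy of $A$. Then the interior of $B\setminus T$ contains a Legendrian curve with $\tb=-1$ that is isotopic in $B\setminus T$ to the equator.
\end{proposition}

\begin{proof}
Among Legendrian curves in this isotopy class choose $\lambda$ with the greatest Thurston--Bennequin number $-m$, and suppose $m\geq2$. After an isotopy of the decomposition of $B$, the curve $\lambda$ lies outside the four summands and is joined to their equators by annuli.

\smallskip
\textit{Step 1: $m=2$.} Let $P$ be a thin normal ball around a Legendrian core arc of $\rho_i$. By Proposition~\ref{prop:thin}, after many stabilizations its state is $\Gamma=(u,d)$ with $d>m$ and $\det(v_i,\Gamma)=\epsilon$. Here $v_i$ is the slope of $\rho_i$, written with second coordinate $3$, and the sign $\epsilon$ does not depend on $i$. Thus $d\equiv\epsilon\pmod 3$ for $\rho_1$ and $d\equiv-\epsilon\pmod3$ for $\rho_2$. Since $d$ is even, it is congruent to $2$ modulo $6$ for one tangle and to $4$ for the other.

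Realize the equator of $P$ with $\tb=-d$. As long as $d>m$, the imbalance principle, applied to a convex annulus from this equator to $\lambda$, gives a bypass in $B\setminus T$. Attaching it produces a normal ball whose state $\Gamma'$ has smaller denominator.

The two dividing curves agree outside a disc, and in the local picture of a bypass they can be pushed apart so as to meet in four points. Since $\det(\Gamma,\Gamma')$ is even and nonzero, it equals $\pm2$. The slopes with this property are $k\Gamma+2w$, with $k$ odd and $\det(\Gamma,w)=1$ for a fixed $w$. Only one of them has denominator less than $d$. As $d>3$, that slope is $\Gamma-2v_i$, of denominator $|d-6|$.

The denominators therefore descend through $\dots,14,8,2$ for one tangle and through $\dots,10,4,2$ for the other. By (a) and the choice of $\lambda$ they never fall below $m$. So $m$ occurs in both sequences, and $m=2$.

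\smallskip
\textit{Step 2: an excess.} Let $Q$ be a normal ball whose state has denominator $2$, and take coordinates in which the state is $\Gamma=(1,2)$. The slopes $(0,1)$ and $(1,1)$ are those of $2$-braids both with respect to the equator and with respect to $\Gamma$. They differ by a half twist about the equator, and also by a half twist about $\Gamma$. The formula of Section~\ref{ssec:top} shows that these twists have opposite handedness.

Label the two slopes $w_0,w_1$ so that the twist about $\Gamma$ from $w_0$ to $w_1$ adds a positive crossing. Let $\beta_0,\beta_1$ be the standard braids in $Q$ with respect to $\Gamma$ that have these slopes. Let $Y$ be the standard braid of slope $w_0$ outside $Q$, again with respect to $\Gamma$.

Suppose a transverse tangle $X$ in $Q$ is presented smoothly, with respect to the equator, as a sum of braids and copies of $\alpha$. Let $j(X)$ be the total exponent of the braids in $X\cup Y$, and put
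\[
e(X)=\slk(X\cup Y)-j(X)+2 .
\]
The link $\beta_0\cup Y$ has $\slk=-2$ and $j=0$. The knot $\beta_1\cup Y$ has $\slk=-1$ and $j=-1$. Together with Proposition~\ref{prop:sharp}, this gives
\begin{equation}\label{eq:excess}
e(\beta_0)=0,\qquad e(\beta_1)=2,\qquad
e(X)\leq\begin{cases}2&\text{if $X$ is a braid,}\\0&\text{if $X$ has one copy of $\alpha$.}\end{cases}
\end{equation}

We claim that every such smooth tangle has a transverse realization in $Q$ with $e\geq0$. A full twist about $w_0$ of one handedness takes $\Gamma$ to the equator, and so does a full twist about $w_1$ of the other handedness. By Proposition~\ref{prop:thin}, one of $\beta_0,\beta_1$ therefore contains a ball that is parallel to $Q$ and standard with respect to the equator. Replace its contents by the standard realization of the desired tangle. By Proposition~\ref{prop:braid} this does not decrease $e$, which proves the claim.

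\smallskip
\textit{Step 3: $m\neq2$.} By (a) there is a normal ball $Q\subset B$ meeting $T$ in $X=\alpha+\alpha$, with $\lambda$ on its boundary. An invariant collar of $\partial Q$ contains parallel copies of $\lambda$. Using two of them, we find disjoint normal balls $Q_1,Q_2\subset Q$ meeting $T$ in the two copies $X_1,X_2$ of $\alpha$. All three states have denominator at most $2$. None is the equator, since $m\neq1$, so all have denominator $2$.

Replace each $X_i$ by the braid $\beta_1$ of the ball $Q_i$. This turns $X$ into a tangle $X^0$ that is smoothly a braid. Changes in $\slk$ are local by (c), and so are changes in $j$. Hence \eqref{eq:excess} gives
\[
e(X)=e(X^0)+\bigl(e(X_1)-2\bigr)+\bigl(e(X_2)-2\bigr)\leq-2 .
\]
By Step 2, the same smooth tangle has a realization in $Q$ with $e\geq0$. Substituting it for $X$ increases $\slk(T)$, a contradiction.
\end{proof}

We now construct $\tau_N$. By \cite{OS,ENV} there is a twist knot $J$ with distinct maximal transverse representatives $J_1,\dots,J_N$. Write $J$ as the union of two rational tangles, and choose a core arc of one of them. Realize this arc as a Legendrian arc for each $J_i$. By Proposition~\ref{prop:thin}, after stabilizing we may assume that the thin balls have the same state $\Gamma$ for all $i$.

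Take $\Gamma$ as the equator. The outside tangles are then transverse realizations $\kappa_1,\dots,\kappa_N$, in standard balls, of a single coherent rational tangle $\kappa=p/q$. By stabilizing further we arrange that $q>3$. The integer closures of $\kappa$ have distinct determinants $|p+jq|$, so exactly one of them is $J$. From now on, the closure of a copy of $\kappa$ means this one. The closure of $\kappa_i$ is $J_i$, by Proposition~\ref{prop:braid} and the maximality of $J_i$. A rational tangle has a symmetry that exchanges left and right and preserves slopes, so the $\kappa_i$ can be transplanted into a copy of $\kappa$ with either coherent orientation.

Change $p/q$ by an integer so that $\kappa+A+A$ is alternating. Add one more alternating crossing, if necessary, so that its strands join diagonally opposite ends. Now attach a horizontal twist of two crossings to its two bottom ends, with sign chosen to keep the diagram alternating. The result is $\tau_N$, which is prime by Lickorish's theorem. One strand of $\tau_N$ passes through $\kappa+A+A$ twice in the same direction. Hence any oriented knot containing $\tau_N$ contains a coherent copy of $\kappa+A+A$.

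Call a ball with its equator \textit{admissible} if it is the summand $\kappa$ in a coherent copy of $\kappa+A+A$. Isotopies of balls below are ambient isotopies preserving $T$.

\begin{proposition}\label{prop:invariant}
Let $T$ be maximal. Every admissible ball is isotopic to a standard one, by an isotopy supported in the corresponding ball $\kappa+A$. Two isotopic standard admissible balls have transversely isotopic closures.
\end{proposition}

\begin{proof}
The first statement follows from Proposition~\ref{prop:anchor} and (a).

Call a ball $Q$ \textit{flanked} if its equator is joined by annuli, as in (a), to two Legendrian curves with $\tb=-1$, one inside $Q$ and one outside. Then there are parallel standard balls $Q^-,Q^+$ with $Q^-\subset\operatorname{int}Q$ and $Q\subset\operatorname{int}Q^+$. If $Q_t$ is an isotopy of flanked balls, then
\begin{equation}\label{eq:sandwich}
Q_t^-\subset Q_{t'}\subset Q_{t'}^+\qquad\text{for all $t'$ close to $t$,}
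\end{equation}
and these balls are parallel.

First let $R$ be a standard ball meeting $T$ in $\kappa+A$. Let $P_0,P_1$ be standard balls for the summand $\kappa$, related by an isotopy supported in the interior of $R$. A thin invariant collar of $\partial R$ is fixed by the isotopy and contains parallel Legendrian equators with $\tb=-1$. Enlarge $P_0$ along an annulus to a ball $Q_0$ that reaches into the collar and engulfs some but not all of these equators. Its images $Q_t$ under the isotopy are all flanked.

By \eqref{eq:sandwich} and Proposition~\ref{prop:nested}, the closure of $T\cap Q_t^+$ is locally constant in $t$. Since $P_i\subset Q_i^+$, the balls $P_0$ and $P_1$ have the same closure. Standard balls for $\kappa$ exist in $R$ by (a). Thus $R$, together with an isotopy class of summands $\kappa$ inside it, determines a transverse knot $J(R)$. If $R\subset R'$ are parallel standard balls, then $J(R)=J(R')$, because the same ball for $\kappa$ computes both.

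Now let $P_0,P_1$ be standard admissible balls related by an arbitrary isotopy. Extend $P_0$ to a copy of $\kappa+A+A$ and carry it along the isotopy. Let $B_t$ be the resulting ball $\kappa+A$. Proposition~\ref{prop:anchor}, applied to the copy of $A$ inside $B_t$ and to the copy outside, shows that $B_t$ is flanked. By \eqref{eq:sandwich}, the knot $J(B_t^+)$ is locally constant in $t$. For $t=0,1$ it is the closure of $T\cap P_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $K$ be a prime oriented knot containing $\tau_N$, and let $T$ be a maximal representative. We first locate all admissible balls.

Let $B$ be the ball $\kappa+A$ in a coherent copy of $\kappa+A+A$. The tangle inside $B$ is prime. The tangle outside has no local knot: otherwise, $K$ being prime, $A$ would lie in a ball meeting $K$ in an unknotted arc, contrary to Krebes's theorem. The outside tangle is the sum of $A$ and a tangle whose strands join its left side to its right side, so it too is prime. Hence $\partial B$ is incompressible.

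Removing the two copies of $\alpha$ from $B$ leaves a Seifert fibered orbifold. Its regular fibers are parallel to the equator, and its exceptional fibers have orders $q,3,3$. By \cite{BS} it is isotopic to a fibered part of a Seifert piece of the characteristic splitting. The admissible ball then becomes a fibered neighborhood of an exceptional fiber of order $q$.

It follows that there are finitely many isotopy classes of admissible balls, and that they have disjoint representatives $P_1,\dots,P_k$ with $k\geq1$. The exceptional fibers in $A$ have order at most $3<q$, so each $P_l$ lies in a ball $\kappa+A$ disjoint from the others. Applying Proposition~\ref{prop:invariant} to one ball at a time, we make all the $P_l$ standard and keep them disjoint.

Let $T_i$ be obtained from $T$ by transplanting $\kappa_i$ into every $P_l$. It has knot type $K$. Since $J_i$ is maximal, (c) shows that $\slk(T_i)\geq\slk(T)$, so $T_i$ is maximal. By Proposition~\ref{prop:invariant}, every standard admissible ball for $T_i$ has closure $J_i$. A transverse isotopy extends to a contact isotopy, which takes standard admissible balls to standard admissible balls and preserves their closures. Hence $T_1,\dots,T_N$ are distinct.
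\end{proof}

\section{Proof of Theorem~\ref{thm:generic}}\label{sec:generic}

Let $p_n$ be the number of knots in $\K$ with at most $n$ crossings. In view of Theorem~\ref{thm:local}, it suffices to prove the following.

\begin{proposition}\label{prop:pattern}
Let $\tau$ be a prime tangle with an alternating diagram. For large $n$, at most $\exp(-c(\log n)^{3/2})\,p_n$ knots in $\K$ with at most $n$ crossings fail to contain $\tau$.
\end{proposition}

Below, $C$ and $c$ denote positive constants that depend only on $\tau$. There are at least $c2^n$ two-bridge knots with at most $n$ crossings \cite{ES}, so $p_n\geq c2^n$. Counting planar maps shows that there are at most $C^{k+b}$ diagrams with $k$ crossings and $b$ ends and no closed component, and at most $C^k$ knot diagrams with $k$ crossings; see \cite{We}. By additivity of genus, a knot with at most $n$ crossings has at most $n$ prime summands.

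The idea is to turn a knot that avoids $\tau$ into many knots of $\K$ with no more crossings. We do so by surrounding parts of its diagram with rings that can be recognized afterwards.

\subsection{Markers}

Let $G\subset S^3$ be a connected $4$-valent graph with a small ball around each vertex. Call $G$ \textit{prime} if:
\begin{enumerate}
\item[(P1)] no disc outside $G$ and the vertex balls has essential boundary on a punctured vertex sphere;
\item[(P2)] every sphere that misses the vertex balls and meets $G$ twice bounds a ball meeting $G$ in an unknotted arc.
\end{enumerate}
Filling some vertex balls with prime tangles preserves these properties, provided the result is connected, and the filled spheres are incompressible. To see this, intersect a given disc or twice-punctured sphere with the filled spheres, and take an innermost disc with at most one puncture. By parity its boundary bounds a disc on the vertex sphere with the same number of punctures, using (P1) or primeness of the tangle when there are none. It can then be removed by irreducibility or by the absence of local knots.

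When filling all vertices of a diagram of $G$, we can always obtain a knot. Choose at each vertex one of the two noncrossing pairings so as to minimize the number of components; if two components met at a vertex, switching there would merge them. Rotating an alternating tangle and adding at most two crossings gives it any prescribed pairing and checkerboard type, without changing its homeomorphism type.

For a rational number $\nu\in[0,1)$ with odd denominator, let $\omega_\nu=\nu+\frac13+\frac12+\frac13$. This is a prime alternating tangle. One strand, taken alone, is knotted as a trefoil. The other is knotted as the sum of a trefoil and the two-bridge knot of $\nu$.

Take the edge graph of an octahedron, which is prime, and distinguish one vertex. Fill the opposite vertex with $\tau$, one adjacent vertex with $\omega_\nu$, and the other three with $\omega_0$. Do this so that the diagram is alternating and has no closed component. The complement of the distinguished vertex ball is a prime alternating tangle $M_\nu$, which we call a \textit{marker}. It has three further properties.
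\begin{enumerate}
\item[(M1)] No unknot meets a ball in one or both strands of $M_\nu$. Indeed, it would contain either a knotted strand of some $\omega_\nu$ as a local knot, or the tangle $\frac13+\frac12+\frac13$.
\item[(M2)] The part $O$ of $M_\nu$ outside the five filled balls is the double of a regular ideal octahedron, so it is a hyperbolic orbifold. By Mostow rigidity, its self-homeomorphisms induce only finitely many mapping classes on its boundary spheres.
\item[(M3)] The number of pieces homeomorphic to $O$ in the characteristic splitting of $M_\nu$ is independent of $\nu$, since $\omega_\nu$ is Seifert fibered.
\end{enumerate}

\subsection{Cages}

For each $K\in\K$ with at most $n$ crossings that does not contain $\tau$, fix a minimal diagram $D\subset S^2$, alternating if $\K$ is the alternating class. All curves in $S^2$ will be simple, closed and transverse to $D$, and will meet $D$. The \textit{length} of a curve is its number of intersections with $D$. Capping a curve above and below gives a sphere in $S^3$, and we call the curve the \textit{rim} of that sphere. Disjoint curves give disjoint spheres, and a disc $\Delta\subset S^2$ gives a ball $B_\Delta$.

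A \textit{trivial ball} is a ball meeting $K$ in one unknotted arc. A disc $\Delta$ is \textit{disposable} if $B_\Delta$ lies in the interior of a trivial ball. The two sides of a curve cannot both be disposable, since one trivial ball would then contain the knotted complement of the other. A family of disjoint discs is \textit{jointly disposable} if its balls lie in a union of disjoint trivial balls. If we alter $D$ inside such discs, keeping it a knot, then $K$ is a prime summand of the new knot.

A family of disjoint curves is \textit{essential} if no trivial ball, with boundary disjoint from their spheres, contains one of these spheres. A single curve is essential exactly when neither side is disposable, and then we also call its two sides essential. Any family of disjoint essential curves is essential.

Choose a nonempty essential family of total length $\ell$, with a preferred side for each curve. Select some of the preferred discs, pairwise disjoint and containing no other curve of the family. \textit{Empty} these discs by smoothing all their crossings, one at a time, so that the diagram remains a knot. Let $t$ be the number of crossings smoothed. The resulting knot $K^\flat$, together with the spheres, their oriented rims and their preferred sides, is a \textit{caged knot} of type $(\ell,t)$. We consider caged knots up to orientation-preserving homeomorphism.

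\begin{proposition}\label{prop:cage}
There is a constant $C_1$ such that, for $t\geq C_1\ell$, there are at most $C^\ell2^{-t}p_n$ caged knots of type $(\ell,t)$.
\end{proposition}

\begin{proof}
Replace each curve by two parallel copies, called \textit{rings}. Let $G$ be the union of $K^\flat$ and the rings, with a vertex at each of the $2\ell$ intersection points.

\smallskip
\textit{The graph $G$ is prime.} The four ends at a vertex remain connected when the vertex is deleted, because its ring meets $K^\flat$ elsewhere. This gives (P1).

For (P2), let $F$ be a sphere meeting $G$ twice. If $F$ meets a ring, then it misses $K^\flat$, so one side of $F$ contains only an arc of that ring. This arc is unknotted. If $F$ misses the rings, an innermost circle argument moves it off the hemispheres that they bound. If $F$ now lies in an emptied ball, it cuts off an arc of a crossingless tangle. Otherwise $F$ is a twice-punctured sphere for the prime knot $K$, so it bounds a trivial ball. This ball contains none of our spheres, since the family is essential.

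\smallskip
\textit{Encoding.} Fill one vertex with $M_\nu$ and the others with $M_0$, so as to obtain a knot $K'$. It is prime. Doubling the curves leaves the checkerboard coloring unchanged at the crossings of $K^\flat$, so we can make $K'$ alternating when $D$ is. For suitable $C_1$, there are at least $c2^{t-C_1\ell}$ choices of $\nu$, with distinct two-bridge knots, for which $K'$ has at most $n$ crossings. It remains to show that each $K'$ arises from at most $C^\ell$ pairs consisting of a caged knot and a value of $\nu$.

\smallskip
\textit{Recognizing the markers.} Suppose two such pairs give the same knot $K'$, and let $M$ be a marker ball of the first. By (M2) and \cite{BS}, we may assume that $\partial M$ and the boundaries of the marker balls of the second all belong to the characteristic splitting. By (M3), nested marker balls coincide. Nor can $M$ and a marker ball of the second pair cover $S^3$, since $M$ would then contain all the remaining ones. So $M$ is either a marker ball of the second pair or disjoint from all of them.

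In the latter case $M$ misses the rings of the second pair, by (M1). Its boundary is incompressible, so we can move it off their hemispheres. It cannot lie in an emptied ball, by (M1), because a crossingless tangle can be completed to an unknot. Hence $M$ is a tangle in the original knot $K$, which then contains $\tau$. This is a contradiction, so the two pairs have the same marker balls.

In particular $K'$ determines $\nu$ up to $C\ell$ choices, through the knot types of the strands in its markers. Give each vertex ball of $G$ coordinates that record the oriented ring, the preferred side, and which of the two parallel copies the ring is. By (M2), $K'$ determines $G$ with these coordinates up to $C^\ell$ choices.

\smallskip
\textit{Recovering the spheres.} Each hemisphere is a disc in the exterior of $G$. The coordinates determine its boundary up to a number of twists $t_e$ around each edge $e$ of its ring. Two candidates for the boundary are both null-homologous, so $\sum t_e\mu_e=0$, where $\mu_e$ is the meridian of $e$. Linking this class with the cycle formed by $e$ and an arc of $K^\flat$ gives $t_e=0$. The boundaries are therefore determined. Since the exterior of $G$ is irreducible, they determine the system of hemispheres up to isotopy, and hence the caged knot.
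\end{proof}

\subsection{Dividing a diagram}

Put
\[
r=(\log n)^{3/2},\qquad b=r^{3/5}=(\log n)^{9/10}.
\]
A disc is \textit{short} if its boundary has length at most $b$, and both it and its complement contain at least $r/4$ crossings. A \textit{circuit} is a family of disjoint disposable short discs that is not jointly disposable.

\begin{proposition}\label{prop:divide}
Let $\Delta$ be $S^2$ or an essential short disc, containing $s\geq r^3$ crossings. There is a family $\D(\Delta)$ of short discs in $\Delta$, with disjoint boundaries, such that:
\begin{enumerate}
\item any two are disjoint or nested, and nested ones contain different numbers of crossings;
\item if $D$ has no circuit and fewer than $\sqrt s$ of these discs are essential, then some jointly disposable family in $\Delta$ contains all but $Cs/r^{1/10}$ of the crossings in $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
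Let $P\subset S^2$ be a connected subsurface with $s_P>r$ crossings and total boundary length $b_P$. Collapse each boundary circle to a point, and subdivide the resulting map to a triangulation with $O(s_P+b_P)$ vertices. Miller's theorem \cite{Mi} gives a simple cycle of length $O(\sqrt{s_P+b_P})$ with at most $2s_P/3$ crossings strictly on each side. Push it off the crossings that it meets, distributing them to balance the two sides. This cuts $P$ into two connected pieces, each having between $s_P/4$ and $3s_P/4$ crossings.

Starting from $\Delta$, repeat until all pieces have between $r/4$ and $r$ crossings. Let $L$ be their total boundary length. The pieces that were cut and had $2^kr<s_P\leq2^{k+1}r$ overlap at most threefold, so there are at most $3s/(2^kr)$ of them. Applying the Cauchy--Schwarz inequality and summing over $k$ gives $L\leq b+C\sqrt{s(s+L)/r}$. Hence $L\leq Cs/\sqrt r$.

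Shrink the pieces slightly to make them disjoint. Choose a base point outside $\Delta$ or, if $\Delta=S^2$, in one piece, which we discard. Each remaining piece has an outer boundary circle, bounding a disc that contains the piece and misses the base point. Discard the pieces whose outer boundary is longer than $b$, and let $\D(\Delta)$ consist of the discs of the others. Then (1) holds, and the discarded pieces contain at most $r(1+L/b)\leq Cs/r^{1/10}$ crossings.

For (2), take the disposable sides of the inessential boundary circles. They lie in $\Delta$, because the complement of an essential disc is not disposable. No two of them cover $S^2$, since no curve has two disposable sides. The maximal ones are therefore disjoint, and they are jointly disposable because there is no circuit.

A piece not covered by them is discarded, or has essential outer boundary, or has an outer boundary whose outer side is disposable. Pieces of the last kind have nested discs, and all but the innermost are covered. The uncovered crossings thus number at most $Cs/r^{1/10}+r\sqrt s+r$.
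\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
Call two discs \textit{twins} if the parts of $K$ in their balls are related by an orientation-preserving homeomorphism respecting the oriented rims. There are at most $b$ ways to glue a given tangle into a sphere with a short rim, matching rims and ends.

We sort the knots avoiding $\tau$ into five cases, each excluding the earlier ones. Each case will contain at most $e^{-cr}p_n$ knots. Since $r/\log n\to\infty$, polynomial factors in $n$ are harmless.

\smallskip
\textit{Case 1: $D$ has a circuit.} Take a minimal circuit $\Delta_1,\dots,\Delta_k$, so that $k\geq2$. We claim that its boundary curves form an essential family. Otherwise some trivial ball $B$ contains a nonempty subfamily of the balls $B_{\Delta_i}$ and misses the rest. By minimality the rest lie in disjoint trivial balls. We can shrink $B$ along $K$ without moving the rest, so these trivial balls can be chosen with boundaries missing $B$. The whole circuit is then jointly disposable, a contradiction.

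Cage these curves and empty $\Delta_2,\dots,\Delta_k$, which are jointly disposable. Then $K$ is a prime summand of $K^\flat$, so each caged knot arises from at most $n$ knots. Here $t\geq(k-1)r/4$ and $\ell\leq kb=o(t)$. Summing Proposition~\ref{prop:cage} over $\ell$ and $t$ gives the bound.

\smallskip
\textit{Case 2: two disjoint essential short discs are twins.} Cage both and empty one. We recover $K$, up to $2b$ choices, by copying the contents of one ball into the other. Here $t\geq r/4$ and $\ell\leq2b$, so Proposition~\ref{prop:cage} again gives the bound.

\smallskip
\textit{Case 3: some essential short disc $\Delta$ has $s\geq r^3$ crossings, and fewer than $\sqrt s$ discs of $\D(\Delta)$ are essential.} Cage $\Delta$ and empty it, so that $t=s$ and $\ell\leq b$. By Proposition~\ref{prop:divide}, refilling $\Delta$ with some diagram having at most $Cs/r^{1/10}$ crossings gives a knot with $K$ as a prime summand. Each caged knot therefore arises from at most $ne^{o(s)}$ knots, and we sum Proposition~\ref{prop:cage} over $s$.

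\smallskip
\textit{Case 4: $D$ has fewer than $\sqrt n$ crossings, or fewer than $n^{1/4}$ discs of $\D(S^2)$ are essential.} By Proposition~\ref{prop:divide}, $K$ is a summand of a knot with $o(n)$ crossings. There are only $e^{o(n)}$ such $K$, while $p_n\geq c2^n$.

\smallskip
\textit{Case 5: all other knots.} The family $\D(S^2)$ contains at least $n^{1/4}$ essential discs. No two of them are twins. For disjoint discs this is because Case 2 fails. For nested discs, replacing the contents of the larger by those of the smaller would reduce the crossing number of $D$.

Let $\Delta_1$ be an innermost one of these discs. Among all essential short discs contained in $\Delta_1$, choose $\Delta_0$ with the fewest crossings, say $s$. Then $s<r^3$. Otherwise, as Case 3 fails, $\D(\Delta_0)$ would contain at least two essential discs, and one of them would have fewer crossings.

Put $k=\lfloor s/(C_1b)\rfloor-1$. Choose any $k$ essential discs of $\D(S^2)$ other than $\Delta_1$. Cage them together with $\Delta_0$, and empty $\Delta_0$. Then $t=s\geq C_1\ell$. The number of choices is at least
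\[
\binom{\lceil n^{1/4}\rceil-1}{k}\geq n^{k/5}\geq\exp\bigl(cs(\log n)^{1/10}\bigr).
\]
Suppose we are given the caged knot, the sphere that was emptied, and the diagram it contained. The last two items range over at most $C^s$ possibilities. From these data we recover $K$ and the twin classes of the chosen discs, and hence the choice itself. By Proposition~\ref{prop:cage}, the number of knots in this case with a given value of $s$ is at most
\[
C^s\exp\bigl(-cs(\log n)^{1/10}\bigr)\,p_n\leq e^{-s}p_n .
\]
Summing over $s\geq r/4$ completes the proof.
\end{proof}

Applying Proposition~\ref{prop:pattern} to $\tau_N$ and then Theorem~\ref{thm:local} proves Theorem~\ref{thm:generic}.

\begin{thebibliography}{99}

\bibitem{BeM} Y. Belousov and A. Malyutin, \textit{Hyperbolic knots are not generic}, arXiv:1908.06187.

\bibitem{BM} J. Birman and W. Menasco, \textit{Stabilization in the braid groups II: transversal simplicity of knots}, Geom. Topol. \textbf{10} (2006).

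\bibitem{BMP} M. Boileau, S. Maillot, and J. Porti, \textit{Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses \textbf{15}, 2003.

\bibitem{BS} F. Bonahon and L. Siebenmann, \textit{The characteristic toric splitting of irreducible compact $3$-orbifolds}, Math. Ann. \textbf{278} (1987).

\bibitem{Ch} H. Chapman, \textit{On the structure and scarcity of alternating knots}, arXiv:1804.09780.

\bibitem{DP} I. Dynnikov and M. Prasolov, \textit{An algorithm for comparing Legendrian knots}, arXiv:2309.05087.

\bibitem{El} Y. Eliashberg, \textit{Contact $3$-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem{ES} C. Ernst and D. Sumners, \textit{The growth of the number of prime knots}, Math. Proc. Cambridge Philos. Soc. \textbf{102} (1987).

\bibitem{Et} J. Etnyre, \textit{Legendrian and transversal knots}, Handbook of Knot Theory, Elsevier, 2005.

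\bibitem{EH2} J. Etnyre and K. Honda, \textit{On connected sums and Legendrian knots}, Adv. Math. \textbf{179} (2003).

\bibitem{EH3} J. Etnyre and K. Honda, \textit{Cabling and transverse simplicity}, Ann. of Math. \textbf{162} (2005).

\bibitem{ELT} J. Etnyre, D. LaFountain, and B. Tosun, \textit{Legendrian and transverse cables of positive torus knots}, Geom. Topol. \textbf{16} (2012).

\bibitem{ENV} J. Etnyre, L. Ng, and V. V\'ertesi, \textit{Legendrian and transverse twist knots}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem{EV} J. Etnyre and V. V\'ertesi, \textit{Legendrian satellites}, Int. Math. Res. Not. (2018); arXiv:1608.05695.

\bibitem{FV} V. F\"oldv\'ari and V. V\'ertesi, \textit{Bounds on Legendrian double twist knots}, arXiv:2610.10747.

\bibitem{FW} J. Franks and R. Williams, \textit{Braids and the Jones polynomial}, Trans. Amer. Math. Soc. \textbf{303} (1987).

\bibitem{Gi} E. Giroux, \textit{Convexit\'e en topologie de contact}, Comment. Math. Helv. \textbf{66} (1991).

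\bibitem{Ho} K. Honda, \textit{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).

\bibitem{KN} T. Khandhawit and L. Ng, \textit{A family of transversely nonsimple knots}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{Kr} D. Krebes, \textit{An obstruction to embedding $4$-tangles in links}, J. Knot Theory Ramifications \textbf{8} (1999).

\bibitem{Li} W. B. R. Lickorish, \textit{Prime knots and tangles}, Trans. Amer. Math. Soc. \textbf{267} (1981).

\bibitem{Me} W. Menasco, \textit{Closed incompressible surfaces in alternating knot and link complements}, Topology \textbf{23} (1984).

\bibitem{Mi} G. Miller, \textit{Finding small simple cycle separators for $2$-connected planar graphs}, J. Comput. System Sci. \textbf{32} (1986).

\bibitem{Mo} H. Morton, \textit{Seifert circles and knot polynomials}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986).

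\bibitem{OS} P. Ozsv\'ath and A. Stipsicz, \textit{Contact surgeries and the transverse invariant in knot Floer homology}, J. Inst. Math. Jussieu \textbf{9} (2010).

\bibitem{Th} M. Thistlethwaite, \textit{On the structure and scarcity of alternating links and tangles}, J. Knot Theory Ramifications \textbf{7} (1998).

\bibitem{We} D. Welsh, \textit{On the number of knots and links}, Colloq. Math. Soc. J\'anos Bolyai \textbf{60} (1992).

\end{thebibliography}

\end{document}
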